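# Semistability of discrete linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every finitely presented discrete subgroup $G$ of $\mathrm{GL}_n(\mathbb C)$ is semistable at infinity, and hence that $H^2(G;\mathbb ZG)$ is free abelian. This includes all finitely presented subgroups of $\mathrm{GL}_n(\mathbb Z)$. We convert a failure of semistability into an invariant measure on walls, and this measure into a splitting over a virtually polycyclic subgroup. Strong accessibility completes the proof.

## 0 Introduction

This paper concerns the topology at infinity of linear groups. A finitely presented group is "semistable at infinity" if, in the universal cover of a finite presentation complex, any two proper rays converging to the same end are properly homotopic. Geoghegan conjectured in 1979 that every finitely presented group is semistable. By [GeM], this would imply that $H^2(G;\mathbb ZG)$ is always free abelian, answering a question attributed to Hopf.

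For a one-ended hyperbolic group, semistability follows from the absence of global cut points in the boundary [BeM]. Bowditch [Bo] established this for strongly accessible groups by induction over a hierarchy of splittings, and Swarup [Sw] proved it in general. The conjecture is also known for groups with an infinite finitely generated normal subgroup of infinite index [Mi1], for one-relator groups, and for Coxeter and Artin groups. The survey [Mi2] describes these and other cases, and [BiM] treats the homological question for projective groups.

We prove the following (Theorem 7.1).

**Theorem.** *Every finitely presented discrete subgroup $G$ of $\mathrm{GL}_n(\mathbb C)$ is semistable at infinity. In particular, $H^2(G;\mathbb ZG)$ is free abelian.*

This covers all finitely presented subgroups of arithmetic groups, and all finitely presented Kleinian groups in every dimension. No assumption is made about rank, covolume, distortion or geometrical finiteness. The conjecture for arbitrary finitely presented groups remains open.

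The overall plan is that of [Bo]. Semistability passes from the vertex groups of a splitting to the whole group [MiT], and Louder and Touikan [LT] have proved the form of strong accessibility we need. The difficulty lies with the groups which do not split, since there is no longer a boundary in which to look for cut points. Our substitute is the following (Theorem 6.3).

**Theorem.** *A torsion-free, one-ended, finitely presented discrete subgroup of $\mathrm{GL}_n(\mathbb C)$ which is not semistable has a virtually polycyclic subgroup of codimension one.*

If semistability fails, there are arbitrarily large minimal hypersurfaces with bounded boundary. They converge to an invariant measure on "walls", and the group acts amenably on the space of walls. If the walls do not cross, we obtain a tree. In higher rank, however, two typical walls might cross along an infinite set. We show that one of the four corners then has a boundary of polynomial growth. Walls of nearly least growth, in turn, cut the group into too few pieces for such crossings to occur.

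Several ingredients are familiar. The limiting measures are in the spirit of Plante [P] and of Benjamini and Schramm [BeS]. Comparing a least cut with its corners goes back to Stallings [St], and tracks to Dunwoody [Du]. We also adapt arguments of Furstenberg [Fur] and Farrell [Fa]. The relation between splittings and separating sets of small growth is studied for hyperbolic groups in [BeGT].

Section 1 reformulates semistability in terms of coverings. Sections 2 and 3 introduce wall systems and construct one. Section 4 uses algebraic groups to describe intersections of walls. Section 5 contains the two growth arguments, and Section 6 produces the codimension-one subgroup. We apply strong accessibility in Section 7.

## 1 Coverings and sections

A discrete subgroup of $\mathrm{GL}_n(\mathbb C)$ with no non-abelian free subgroup is virtually polycyclic ([T] and [R, Chapter III]). Thus, for discrete linear groups, "amenable", "virtually polycyclic" and "slender" (every subgroup is finitely generated) are equivalent. Ascending chains of such subgroups of a discrete group stabilise.

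*Throughout Sections 1–6, $G\le \mathrm{GL}_n(\mathbb C)$ is discrete, torsion-free, one-ended, finitely presented, and not semistable.*

Let $X$ be the 2-skeleton of a simply connected Rips complex of $G$. Its vertex set is $G$, and the neighbours of $x$ are the points $xs$, with $s$ in a finite symmetric set $S$. We write $|x|$ for word length, $B(x,r)$ for a ball, and $B(r)=B(1,r)$. Fix a geodesic word for each $g\in G$. This determines a *standard path* from $x$ to $xg$. The letter $C$ denotes a constant which may change from line to line.

Given $h\subseteq G$, let $\delta h$ be the set of edges with exactly one endpoint in $h$, and let $W(h)$ be the set of their endpoints. The *sides* of $h$ are $h$ and $G\setminus h$. Intersecting a side of $h$ with a side of $h'$ gives a *corner*, and $h,h'$ are *nested* if some corner is empty. We add sets modulo 2.

A set is *$A$-finite* if it lies in finitely many $A$-orbits. A subgroup $A$ has *codimension one* if it preserves some $h$ such that $\delta h$ is $A$-finite but neither side of $h$ is. An edge group of a non-trivial splitting has codimension one.

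For finite $K\subseteq G$, let $X_K$ be the unbounded component of the full subcomplex on $G\setminus K$. Semistability is equivalent to the Mittag-Leffler condition on the groups $\pi_1(X_K)$, based along a proper ray (see [Mi2]). So there is an exhaustion $K_0\subseteq K_1\subseteq\cdots$ such that the images of $\pi_1(X_{K_i})$ in $\pi_1(Y)$ do not stabilise, where $Y=X_{K_0}$. Let $Y_i\to Y$ be the covering corresponding to the $i$th image, and let $\sigma_i:X_{K_i}\to Y_i$ be the canonical lift.

By a *section* of $Y_i$ we mean a choice of lift for each vertex of $Y$, agreeing with $\sigma_i$ outside a finite set. An edge of $Y$ is *broken* if the chosen lifts of its endpoints are not adjacent. A section with no broken edge in $X_{K_j}$ lifts $X_{K_j}$ to $Y_i$. Taking a basepoint far out along the ray, we see that the $j$th image is then contained in the $i$th. Hence:

$(*)$ *For any finite set of edges, only finitely many $Y_i$ have a section whose broken edges all lie in that set.*

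**Lemma 1.1.** *Let $a_i$ be the least number of broken edges of a section of $Y_i$. Then $a_i\to\infty$.*

*Proof.* Suppose that $a_i$ is bounded on a subsequence, and choose minimal sections. By $(*)$, after passing to a further subsequence, there are $r$ and $x_i\to\infty$ such that $B(x_i,r)$ contains a broken edge, while the distance from $x_i$ to the broken edges not contained in this ball tends to infinity.

Let $F$ be the finite set of vertices outside $X_{B(r)}$. Its neighbours in $X_{B(r)}$ lie in a finite connected subgraph $F'$ of $X_{B(r)}$. Since $X$ is simply connected, for large $i$ the covering is trivial over a ball containing $x_i(F\cup F')$. Over $x_iF'$ the section lies in one sheet. Redefining it to lie in that sheet over $x_iF$ reduces the number of broken edges, a contradiction. ∎

Let $\mathcal E$ be the set of sequences $(s_i)$, where $s_i$ is a section of $Y_i$. We identify two sequences if they agree outside a finite set independent of $i$. Define $(gs)_i(x)$ by transporting $s_i(xg)$ back along the standard path from $x$ to $xg$. This makes sense for all but finitely many $x$. It defines an action of $G$ on $\mathcal E$, since all but finitely many translates of any given loop are null-homotopic in $Y$. By $(*)$, $G$ fixes no point of $\mathcal E$.

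The next lemma recasts arguments of the kind used in [Mi1].

**Lemma 1.2.**

1. *A non-trivial element fixes at most one point of $\mathcal E$. Thus point stabilisers are malnormal.*
2. *A non-cyclic subgroup with a non-trivial normal abelian subgroup fixes a point of $\mathcal E$.*
3. *Any subgroup with a non-trivial normal abelian subgroup lies in a malnormal subgroup which is cyclic or fixes a point of $\mathcal E$.*

*Proof.* (1) Suppose $g\ne1$ fixes $(s_i)$ and $(s_i')$. For $x$ outside a finite set $F$ independent of $i$, the sections $s_i,s_i'$ agree at $x$ if and only if they agree at $xg$. For all but finitely many $x$, one of the half-orbits $\{xg^j\}_{j\ge0}$ and $\{xg^j\}_{j\le0}$ misses $F$. The sections agree far along it, so they agree at $x$.

(2) First consider a subgroup $\mathbb Z^2$, and choose an equivariant cellular map of the square-tiled plane into $X$. Each coset gives a translate of this plane. All but finitely many translates lie in $Y$, and the others do so after we remove a square. On each of the resulting planes or annuli, the lift given by $\sigma_i$ near infinity extends uniquely to a continuous lift. These lifts define a fixed point of $\mathbb Z^2$.

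By (1), if a non-trivial subgroup fixes a point then so does its normaliser. Now let $A$ be a non-trivial normal abelian subgroup of a non-cyclic group $\Gamma$. If $A$ contains $\mathbb Z^2$, we are done. Otherwise $A\cong\mathbb Z$. If its centraliser in $\Gamma$ were torsion modulo $A$, then $\Gamma$ would be virtually polycyclic, hence virtually cyclic, hence cyclic. So $A$ lies in a subgroup $\mathbb Z^2$, and again we are done.

(3) By (1) and (2), we may assume the subgroup is cyclic. Let $T$ be the identity component of its Zariski closure, and let $P$ be the normaliser of $T$ in $G$. Then $G\cap T$ is a non-trivial normal abelian subgroup of $P$. If $P$ is not cyclic, apply (2). If it is cyclic, then $T$ is the identity component of the closure of each non-trivial subgroup of $P$, so $P$ is malnormal. ∎

In particular, $G$ has no non-trivial normal abelian subgroup, and so is not amenable. The operator
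$$Mf(x)=|S|^{-1}\sum_{s\in S}f(xs)$$
of the simple random walk therefore has norm $\theta<1$ on $\ell^2(G)$.

We shall also use the following consequence of non-amenability. If $P\le G$ is non-amenable and $p$ ranges over a finite generating set of $P$, then for finitely supported $f$ on $G$ and $q=1,2$,
$$\sum_x|f(x)|^q\le C\sum_{x,p}|f(xp)-f(x)|^q.\tag{1}$$

## 2 Wall systems

Let $Z$ be the variety of complete flags in $\mathbb C^n$.

**Definition.** A *wall system* is a standard $\sigma$-finite measure space $(\Omega,\nu)$ with a free measure-preserving action of $G$, together with equivariant measurable maps $\omega\mapsto\xi_\omega\in Z$ and $\omega\mapsto h_\omega\subseteq G$. We require that $h_\omega\neq\emptyset,G$, and that
$$N=\{\omega: 1\in W_\omega\},\qquad\text{where } W_\omega=W(h_\omega),$$
has finite positive measure.

We refer to the $h_\omega$ as *walls*, and ignore null sets. The measure $d(x,y)$ of the set of walls separating $x$ from $y$ is an invariant pseudometric, with $d(x,y)\le\nu(N)|x^{-1}y|$.

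We identify an equivariant family of functions $f_\omega$ on $G$ with the function $\omega\mapsto f_\omega(1)$ on $\Omega$, and call the integral of the latter its *mass*. This defines the mass of an equivariant family of vertex sets. For edge sets, we count the edges at each vertex. Invariance of $\nu$ gives the *mass transport principle*: for equivariant $T\ge0$,
$$\int\sum_yT_\omega(1,y)\,d\nu=\int\sum_xT_\omega(x,1)\,d\nu .$$
We use the same language for other measure-preserving actions, such as that on $\Omega^2$.

One consequence is *recurrence*. Suppose $A$ has finite measure and $f$ is a measurable map to a second countable space. Then, for almost every $\omega$ whose orbit visits $A$ infinitely often, there are distinct $g_i$ with $f(g_i\omega)\to f(\omega)$. To see this, fix a basic open set $O$ and consider the orbits which visit $f^{-1}O$ a finite, non-zero number of times. Let each visit to $A$ share unit mass among the visits to $f^{-1}O$. Mass transport shows that almost all these orbits visit $A$ finitely often.

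Since $G$ is discrete, its actions on $Z$, and hence on $\Omega$, are amenable [Z]. We use three standard consequences.

**(A1)** The representation on $L^2(\Omega)$ is weakly contained in the regular representation [An]. Thus $M$ has norm at most $\theta$ on $L^2(\Omega)$, and any subgroup fixing a non-zero vector is amenable.

**(A2)** The orbit relation is an increasing union of finite equivalence relations [CFW].

**(A3)** The components of an equivariant graph of bounded degree and finite mass have at most two ends [Ad].

If $D$ is an equivariant set of finite mass, then the expected number of visits of the random walk to $D$ is $\sum_{t\ge0}M^t1_D$, which lies in $L^2(\Omega)$ by (A1). So the walk visits $D$ only finitely often. Write $\gamma_\omega(x)$ for the expected number of visits to $W_\omega$, starting at $x$. Note that $M^t\gamma_\omega(x)\to0$.

Call a subset of $G$ *large* if the walk eventually remains in it with positive probability. A large intersection of sides of finitely many walls contains points at which all the corresponding $\gamma_\omega$ are as small as we please. A wall is *essential* if both its sides are large. Two walls *cross* if all four corners are large. A wall system is *essential* if almost all its walls are.

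Let $u_\omega(x)$ be the probability that the walk from $x$ eventually remains in $h_\omega$. Then $Mu=u$ and $|u-1_h|\le\gamma$, so
$$\|u-1_h\|_2^2\le(1-\theta)^{-2}\nu(N).\tag{2}$$

**Lemma 2.1.**

1. *The small (that is, non-large) sides of the inessential walls have finite mass.*
2. *If $F$ is a $G$-invariant function on $\Omega$ and $1_h-F\in L^2(\Omega)$, then almost every wall is inessential.*
3. *If $d$ is bounded on a non-amenable subgroup $P$, there is a unique $P$-invariant function $F$ on $\Omega$ with $1_h-F\in L^2(\Omega)$.*

*Proof.* For an inessential wall, $u$ is identically $0$ or $1$, so the first part follows from inequality (2). In the second part, $u-F$ is an $M$-invariant element of $L^2$, so it vanishes. Thus $u_\omega$ is constant, which is impossible for an essential wall. In the third part, $P$ has a bounded orbit in the affine Hilbert space $1_h+L^2(\Omega)$, and therefore a fixed point. Uniqueness follows from (A1). ∎

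In an essential system, we may replace $h_\omega$ by $\{u_\omega>1/2\}$. We call the result *tidy*. By (2), the change has finite mass. So it does not affect $u$ or the largeness of any intersection of sides, and it changes $d$ by a bounded amount.

*Tidy walls which do not cross are nested.* Indeed, for such walls one of $u\le u'$, $u'\le u$, $u+u'\le1$ or $u+u'\ge1$ holds. The first three cases are immediate. In the last, the maximum principle gives either $u+u'>1$ everywhere or $u+u'\equiv1$.

**Definition.** A wall system is *compatible* if $d$ is bounded on every finitely generated non-amenable subgroup which fixes a point of $\mathcal E$.

The properties of being essential, tidy or compatible all pass to invariant subsets of positive measure.

We shall construct wall systems as limits. Let $\mathcal K_r$ be the set of $(z,h)\in Z\times2^G$ such that $1_h$ is not constant on $B(r)$. These compact open sets exhaust a locally compact space. Suppose that measures $\mu_i$ are bounded on each $\mathcal K_r$, are bounded below on $\mathcal K_1$, and are asymptotically invariant when tested on continuous functions of compact support. Then a subsequence converges to a non-zero invariant Radon measure. Its product with the Bernoulli space $[0,1]^G$ is a wall system, which we call a *limit system*.

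## 3 Minimal sections

**Proposition 3.1.** *There is an essential compatible wall system.*

*Proof.* Let $s_i$ be a section of $Y_i$ with $a_i$ broken edges. For a vertex $v$ of $Y_i$ over $x$, let $h_v$ be the set of $g$ such that the standard path from $x$ to $xg$ lies in $Y$ and lifts to a path from $v$ to $s_i(xg)$. Fix $z\in Z$, and let $\mu_i$ give weight $1/a_i$ to $(x^{-1}z,h_v)$ for each $v$.

For fixed $x$ the sets $h_v$ are disjoint, so at most $|B(r)|$ of them meet $B(r)$. By Lemma 1.1, any fixed finite set of $x$ therefore contributes nothing to the limit. For all other $x$, we may assume that the covering is trivial over $B(x,r)$. Then $h_v\cap B(r)$ records where $s_i$ lies in the sheet through $v$, and it is trivial unless $B(x,r)$ contains a broken edge. This gives the required bounds on $\mu_i$. Replacing $v$ by its neighbour over $xs$ gives asymptotic invariance. So we obtain a limit system.

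*Compatibility.* Let $P$ be finitely generated and non-amenable, and suppose it fixes $(s_i')\in\mathcal E$. Let $D_i$ be the finite set on which $s_i\ne s_i'$. Fix $p\in P$. With boundedly many exceptions, if exactly one of $x,xp$ lies in $D_i$, then the standard path between them contains a broken edge of $s_i$. Applying this to generators of $P$ and using (1), we get $|D_i|\le Ca_i$ for large $i$.

Also, again with boundedly many exceptions, if $h_v$ separates $1$ from $p$ then $x$ or $xp$ lies in $D_i$. There are at most two such $v$ over each $x$. So $d(1,p)\le4C$ for every $p\in P$.

*Essential walls have positive measure.* Suppose not. Then each $u_\omega$ is constant, and $M^T1_h-u\to0$ in $L^2$. Put $q(v)=(M^T1_{h_v})(1)$. The sum of $q$ over each fibre is at most $1$. The energy of $M^T1_h$ at the identity depends only on $h\cap B(T+1)$. So, given $\varepsilon>0$, we can choose $T$ such that for large $i$,
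$$\sum_{vv'\text{ an edge of }Y_i}(q(v)-q(v'))^2\le\varepsilon a_i .$$

Let $f(x)=1-\max q(v)$, where the maximum is over the fibre of $x$, and put $f=0$ off $Y$. This function has finite support. Its change across an edge of $Y$ is at most the greatest change of $q$ across a lift of that edge. By (1), $\sum f^2\le C\varepsilon a_i$ for large $i$, with $C$ independent of $T$.

Define a new section by choosing a maximum of $q$ in each fibre. Suppose it breaks the edge $xy$. Let $v$ be the chosen lift of $x$, and let $v'$ be its neighbour over $y$. Then $q(v)=1-f(x)$ and $q(v')\le f(y)$. So one of $f(x)$, $f(y)$ and $|q(v)-q(v')|$ is at least $1/3$. The new section thus has at most $C\varepsilon a_i$ broken edges. For small $\varepsilon$ this contradicts minimality.

We now restrict to the essential walls. ∎

## 4 Pairs of walls

For $g\in\mathrm{GL}_n(\mathbb C)$ and $\xi\in Z$, let $\beta(g,\xi)\in\mathbb R^n$ have $j$th coordinate $\log(\|gv_j\|/\|v_j\|)$, where $v_j\in\bigwedge^j\mathbb C^n$ represents the $j$-dimensional subspace of $\xi$. This is a continuous cocycle. Given a wall system, put
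$$\chi_\omega(x)=\beta(x^{-1},\xi_\omega),\qquad \Sigma_{\omega,\omega'}=W_\omega\cap W_{\omega'}.$$
Then $\chi_{x^{-1}\omega}(x^{-1}y)=\chi_\omega(y)-\chi_\omega(x)$. In particular, $\chi_\omega$ is $\ell$-Lipschitz for some $\ell\geq1$ independent of $\omega$.

**Definition.** A wall system is *peripheral* if it admits an equivariant measurable map $\Omega\to G/P$, where $P$ is malnormal and either is cyclic or fixes a point of $\mathcal E$. It is *generic* if:

**(G1)** the matrix coefficients of $G$ on $L^2(\Omega)$ vanish at infinity; and

**(G2)** for almost every $(\omega,\omega')$, each subset of $\Sigma_{\omega,\omega'}$ on which $\chi_\omega$ is bounded is finite.

In a peripheral system, $\Sigma_{\omega,\omega'}$ is finite for almost every pair mapping to distinct cosets. Otherwise recurrence would give a non-trivial element fixing both cosets.

**Proposition 4.1.** *Every wall system has an invariant subset of positive measure which is peripheral or generic.*

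*Proof.* As in [Fur], choose an irreducible subvariety $V\subseteq Z$ of least dimension such that $\Omega_0=\xi^{-1}V$ has positive measure. Proper subvarieties of $V$ have null preimage. Let $\Gamma$ be the stabiliser of $V$ in $G$. We replace $\Omega$ by $G\Omega_0$, which is a disjoint union of translates of $\Omega_0$ indexed by $G/\Gamma$. If $\Gamma$ has a non-trivial normal abelian subgroup, then the system is peripheral by Lemma 1.2. Suppose it does not.

Let $H$ be the Zariski closure of $\Gamma$, let $R$ be its solvable radical, and put $\bar H=H/R$. Then $\Gamma\cap R$ is trivial. By Auslander's theorem [R, Theorem 8.24], the closure of the image of $\Gamma$ in $\bar H$, in the usual topology, has solvable identity component. The complex span of its Lie algebra is an ideal, by Zariski density, and so is zero. Thus $\Gamma$ embeds discretely in $\bar H$.

For $\xi\in Z$, let $S_\xi$ be the identity component of the image in $\bar H$ of the stabiliser $H_\xi$. This is a connected solvable subgroup of the semisimple group $\bar H^\circ$. We claim that, for almost all $\omega\in\Omega_0$:

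(a) $S_{\xi_\omega}$ does not contain a given non-trivial connected subgroup of $\bar H$;

(b) for a given $\xi'\in Z$, the group $S_{\xi_\omega}\cap S_{\xi'}$ has no non-trivial unipotent element.

In each case the exceptional flags form a constructible subset of $V$. If this subset were Zariski dense, it would contain a dense open subset of some orbit $H^\circ\xi$. In case (a), the given subgroup would then lie in every conjugate of $S_\xi$, contrary to semisimplicity. In case (b), choose Borel subgroups containing $S_\xi$ and $S_{\xi'}$. A generic conjugate of the first meets the second in a torus, which is again a contradiction. This proves the claim.

We shall also use the fact that orbits of algebraic actions are locally closed. Thus, if $g_i\in H$ and $g_iy\to y$ for a tuple of flags $y$, then $g_i=b_il_i$, where $b_i\to1$ and $l_i\in H_y$.

To prove (G1), it is enough to show that $\nu(A\cap gA)\to0$ as $g\to\infty$ in $\Gamma$, for $A\subseteq\Omega_0$ of finite measure. Suppose this fails, and let $k=\dim H+1$. Then a subset of $A^k$ of positive measure returns to $A^k$ infinitely often. By (a) and induction, the stabiliser of almost every $k$-tuple of flags has finite image in $\bar H$. Recurrence now gives infinitely many elements of $\Gamma$ which are bounded in $\bar H$, a contradiction.

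To prove (G2), let $G$ act on $\Omega^2\times\mathbb R^n$ by
$$g(\omega,\omega',v)=(g\omega,g\omega',v+\beta(g,\xi_\omega)).$$
This action preserves the product measure. If (G2) fails, recurrence gives flags $\xi,\xi'$ as in (b), and distinct $g_i\in\Gamma$, with $g_i(\xi,\xi')\to(\xi,\xi')$ and $\beta(g_i,\xi)\to0$. Write $g_i=b_il_i$ with $l_i\in L=H_\xi\cap H_{\xi'}$. Then $\beta(l_i,\xi)\to0$, so the absolute values of the eigenvalues of $l_i$ tend to $1$. Since $L$ is a triangular algebraic group, the $l_i$ are bounded modulo its unipotent radical. By (b), this radical maps trivially to $\bar H$. Again the $g_i$ are bounded in $\bar H$, a contradiction. ∎

## 5 Walls of polynomial growth

The aim of this section is to prove:

**Proposition 5.1.** *There is an essential, tidy, compatible wall system which either is peripheral or has $\Sigma_{\omega,\omega'}$ finite for almost every crossing pair.*

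By Propositions 3.1 and 4.1, we may suppose that we have an essential, tidy, compatible, generic system $\Omega$ in which the crossing pairs with infinite $\Sigma$ have positive measure. We use it to construct a better system.

Some bookkeeping is needed to retain compatibility. List the finitely generated non-amenable subgroups fixing a point of $\mathcal E$ as $P_1,P_2,\dots$, and put $\hat G=G\sqcup\bigsqcup_jG/P_j$. Let $F_j$ be the $P_j$-invariant function given by Lemma 2.1. Extend $h_\omega$ to a subset of $\hat G$ by including $xP_j$ when $F_j(x^{-1}\omega)>1/2$. The set of walls separating $1$ from the point $P_j\in\hat G$ has finite measure, say $d_j$. Choose $0<w_j\le2^{-j}$ such that $\sum w_j(d_j+d_j^2)<\infty$.

The *links* at $x\in G$ are the pairs $(x,xs)$, each of weight $1$, and the pairs $(x,xP_j)$, of weight $w_j$. For $h\subseteq\hat G$, let $c_h(x)$ be the total weight of the links at $x$ which $h$ separates, and let
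$$c_h[r]=\sum_{x\in B(r)}c_h(x).$$
The notations $\delta h$ and $W(h)$ continue to refer to $h\cap G$.

Call $h$ *$r$-tight* if $1\in W(h)$ and no change of $h$ on $B(r)$ reduces the number of edges of $\delta h$ meeting $B(r)$. Let $m(r)$ be the infimum of $c_h[r]$ over all $r$-tight $h$. This function is non-decreasing and at least $1$.

**Lemma 5.2.** *There is a constant $C_0$ such that, given $a$ and $r_0$, the following holds for all large $r$. Suppose that $c_h[2r]\le r^a$, and that each side of $h$ contains a point of $B(r_0)$ from which the walk stays on that side for $\lfloor\sqrt r\rfloor$ steps with probability at least $1/2$. Then $m(r)\le C_0\,c_h[2r]$.*

*Proof.* Change $h$ on $B(2r)$ so as to minimise the number of boundary edges meeting this ball, and call the result $h'$. The finite set $h+h'$ has at most $2c_h[2r]$ boundary edges. By (1), it has at most $Cc_h[2r]$ points. It follows that $c_{h'}[2r]\le C_0c_h[2r]$.

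Put $T=\lfloor\sqrt r\rfloor$. Since $\|M^T\|=\theta^T$, each side of $h$ has at least $\theta^{-2T}/4$ points in $B(r_0+T)$. For large $r$ this exceeds the size of $h+h'$. So both sides of $h'$ meet that ball, and there is some $y\in W(h')\cap B(r)$. The set $y^{-1}h'$ is $r$-tight. ∎

**Lemma 5.3.** *We have $m(r)\le Cr^{n+2}$ for all large $r$.*

*Proof.* Say that $x$ is a *centre* for $\omega$ if each side of $h_\omega$ contains a point of $B(x,r_0)$ at which $\gamma_\omega<1/4$. Say that $x$ is a *centre* for $(\omega,\omega')$ if each corner contains a point of $B(x,r_0)$ at which $\gamma_\omega+\gamma_{\omega'}<1/4$.

Call $x\in\Sigma_{\omega,\omega'}$ *good* if it is a centre for the pair and, for each $\chi\in\{\chi_\omega,\chi_{\omega'}\}$, at most $r_0$ points $y\in\Sigma_{\omega,\omega'}$ satisfy $|\chi(y)-\chi(x)|\le2$. Let $\mathcal G\subseteq N^2$ be the set of pairs for which $1$ is good. By (G2), we can fix $r_0$ so that $\mathcal G$ has positive measure.

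At most $r_0$ good points are mapped by $\chi_\omega$ into any unit ball of $\mathbb R^n$. So a ball of radius $r\ge1$ in $G$ contains at most $Cr^n$ good points. By mass transport, any equivariant family $f_{\omega,\omega'}\ge0$ satisfies
$$\int_{\mathcal G}\sum_{y\in B(r)}f_{\omega,\omega'}(y)\le Cr^n\operatorname{mass}(f).\tag{3}$$

Given a large $r$, choose, measurably and equivariantly, a maximal set $\Lambda_\omega$ of centres for $\omega$ at mutual distances greater than $r$. There are two cases.

*Case 1: $\operatorname{mass}(\Lambda)\ge r^{-n-2}$.* The balls of radius $r/2$ about points of $\Lambda_\omega$ are disjoint, and $c_h$ has finite mass. By mass transport, the sum of $c_{h_\omega}$ over one such ball is at most $Cr^{n+2}$. Lemma 5.2 gives $m(r/4)\le Cr^{n+2}$.

*Case 2: $\operatorname{mass}(\Lambda)<r^{-n-2}$.* We first claim that, outside a subset of $\mathcal G$ of measure at most $C/r$, the set $\Lambda_\omega\cap B(3r)$ lies on one side of $h_{\omega'}$.

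Let $G$ act on $\Omega\times\mathbb R^n$ through $\beta$, as in Section 4. This action also satisfies (A2). The sets
$$\Lambda_{\omega,v}=\{y\in\Lambda_\omega:|\chi_\omega(y)+v|\le3\ell r+1\}$$
form an equivariant family of mass at most $Cr^{-2}$. Join two of their points when they are at distance at most $6r$.

By (A2), we can partition the vertices of this graph equivariantly into finite sets, so that the edges between different sets have mass at most $r^{-2}$. Keep these edges, together with a maximal forest in each finite set. The resulting subgraph has the same components as the original graph, and its edges have mass at most $Cr^{-2}$.

The endpoints of each such edge are separated by a set of walls $h_{\omega'}$ of measure at most $6r\nu(N)$. So, over the space of triples $(\omega,v,\omega')$, the endpoints of separated edges have mass at most $C/r$. Let every good $x$ with $|\chi_\omega(x)+v|\le1$ send unit mass to each of these endpoints. No point receives more than $r_0$. Hence the triples with $(\omega,\omega')\in\mathcal G$ and $|v|\le1$ for which some edge is separated have measure at most $C/r$. When $|v|\le1$, the set $\Lambda_\omega\cap B(3r)$ lies in one component of our graph. This proves the claim.

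Now let $p(y)$ be an equivariantly chosen point of $\Lambda_\omega\cap B(y,2r)$, whenever this set is non-empty. Put $f(y)=c_{h_\omega}(y)$ if $p(y)$ exists and $h_{\omega'}$ separates it from $y$. Otherwise put $f(y)=0$. Integrating first over $\omega'$, we see that $f$ has mass at most $Cr$. Let $f'(y)$ be the weight of the links at $y$ separated by both walls. Its mass is $\sum_sd(1,s)^2+\sum_jw_jd_j^2<\infty$. By (3), outside a subset of $\mathcal G$ of measure at most $C/r$, the sums of $f$ and $f'$ over $B(r)$ are at most $r^{n+2}$.

For large $r$, we can choose a pair in $\mathcal G$ for which all these conclusions hold, both as stated and with $\omega,\omega'$ interchanged. Since $1$ is a centre, $\Lambda_\omega$ meets $B(r)$. So for $y\in B(r)$, the point $p(y)$ exists and lies in $B(3r)$. Let $k'$ be the side of $h_{\omega'}$ which misses $\Lambda_\omega\cap B(3r)$, and define the side $k$ of $h_\omega$ symmetrically. Then
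$$\sum_{y\in B(r)\cap k'}c_k(y)\le r^{n+2},\qquad\sum_{y\in B(r)\cap k}c_{k'}(y)\le r^{n+2}.$$

Consider a link at $y$ separated by the corner $k\cap k'$. If it is separated by $k$ alone then $y\in k'$, and if by $k'$ alone then $y\in k$. Otherwise it is counted by $f'$. Thus $c_{k\cap k'}[r]\le3r^{n+2}$. Since $1$ is a centre for the pair, Lemma 5.2 gives $m(r/2)\le Cr^{n+2}$. ∎

A *cell* of $k$ walls is one of the $2^k$ intersections obtained by choosing a side of each.

**Lemma 5.4.** *There are an essential compatible wall system and a constant $C_1$ such that, for every $k$, almost every $k$-tuple of walls has at most $C_1k$ large cells.*

*Proof.* By Lemma 5.3, there are arbitrarily large $r$ with $m(4r)\le4^{n+3}m(r)$. For each such $r$, choose a $4r$-tight set $h$ with $c_h[4r]\le C_2m(r)$, where $C_2=2\cdot4^{n+3}$. Write $W=W(h)$, and put
$$e(x)=\max\{0,\ \exp(-|x|/\sqrt r)-\exp(-\sqrt r)\},\qquad e(D)=\sum_{x\in D}e(x).$$
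Thus $e$ is supported in $B(r)$, and $e(W)\ge e(1)\to1$. For fixed $g$,
$$|e(xg)-e(x)|\le o(1)\big(e(x)+\exp(-\sqrt r)\big).\tag{4}$$
The exponential term is negligible when summed over a set of polynomial size.

Fix $z\in Z$, and let $\mu_r$ give weight $e(x)/e(W)$ to $(x^{-1}z,x^{-1}(h\cap G))$. By (4), these measures have a limit system.

*Compatibility.* Let $D$ be the set of $x$ which $h$ separates from $xP_j$. For fixed $j$, the size of $D\cap B(4r)$ is polynomially bounded. For $p\in P_j$, the set $h$ separates $x$ from $xp$ precisely when just one of these points lies in $D$. Applying (1) to $e1_D$ and using (4), we get
$$e(D)\le Ce(W)+o(1)e(D)+o(1).$$
So $e(D)/e(W)$ is bounded. In the limit, $d(1,p)$ is at most twice this bound, for all $p\in P_j$.

*Essential walls have positive measure.* Put $h^T=\{M^T1_h>1/2\}$. This differs from $h\cap G$ only within distance $T$ of $W$. For an integer $t\le r$, replace $h$ by $h^T$ on $B(t)$. Tightness shows that the number of edges of $\delta h$ inside $B(t)$ exceeds the corresponding number for $h^T$ by at most
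$$|S|\cdot\#\{x: |x|=t,\ \operatorname{dist}(x,W)\le T\}.$$
Write $e$ as a positive combination of indicator functions of balls, sum these inequalities, and use (4). In the limit system we obtain $\operatorname{mass}(\delta h)\le\operatorname{mass}(\delta h^T)$ for every $T$. If almost every wall were inessential, the right side would tend to $0$, since $M^T1_h-u\to0$ in $L^2$. So we may restrict to the essential walls.

*Counting cells.* Suppose that a set of $k$-tuples of positive measure has at least $q\ge2$ large cells. Then there are $r_0$, points $x_1,\dots,x_q\in B(r_0)$, and $\eta>0$ with the following property. For every $T$, the set of tuples in $\mathcal K_{r_0}^k$ for which the $x_a$ lie in distinct cells and
$$\sum_{j=1}^k\sum_{t<T}M^t1_{W(h_j)}(x_a)<1/4\quad\text{for all }a$$
has limit measure greater than $\eta$. This set is compact and open, so its $\mu_r^k$-measure exceeds $\eta$ for large $r$.

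To control later times, put $\tau=\sum_{t\ge T}M^t1_{W\cap B(2r)}$. On $\ell^2(G)$ weighted by $\exp(-|x|/\sqrt r)$, the norm of $M$ is at most some fixed $\theta'<1$ when $r$ is large. Therefore
$$\sum_ye(y)\,\tau(yx_a)^2\le C\theta'^{\,2T}e(W),$$
with $C$ independent of $T$ and $r$. Choose $T$ large. By Chebyshev's inequality, for large $r$ we can find $y_1,\dots,y_k\in B(r)$ such that the sets $h_j=y_j^{-1}h$ satisfy the conditions above, and also $\sum_j\tau(y_jx_a)<1/4$ for all $a$. The walk from $x_a$ then stays in its cell for $\lfloor\sqrt r\rfloor$ steps with probability at least $1/2$.

Let $Q_a\subseteq\hat G$ be the cell containing $x_a$. A link is separated by at most two cells, and only if some $h_j$ separates it. Hence
$$\sum_ac_{Q_a}[2r]\le2k\,c_h[3r]\le2kC_2m(r).$$
Lemma 5.2 applies to each $Q_a$, and gives $m(r)\le C_0c_{Q_a}[2r]$. So $q\le2C_0C_2k$. ∎

We need one combinatorial fact (see [BoR]). For $\mathcal F\subseteq\{0,1\}^k$, call $I\subseteq\{1,\dots,k\}$ *strongly shattered* if $\mathcal F$ contains a face of the cube whose free coordinates are $I$. Then at most $|\mathcal F|$ sets are strongly shattered. To see this, split $\mathcal F$ by its last coordinate into $\mathcal F_0,\mathcal F_1\subseteq\{0,1\}^{k-1}$, and apply induction to $\mathcal F_0\cup\mathcal F_1$ and $\mathcal F_0\cap\mathcal F_1$.

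*Proof of Proposition 5.1.* Take the system of Lemma 5.4, tidy it, and apply Proposition 4.1. If the result is peripheral, we are done. Suppose it is generic, and that crossing pairs with infinite $\Sigma$ have positive measure.

Choose $\omega_1,\dots,\omega_k$ independently from the normalised measure on $N$. By recurrence, for suitable $r_0$, each pair has infinitely many centres with some fixed probability $\eta>0$. Condition on such a pair $(\omega_i,\omega_j)$. By (G1),
$$\int_N\gamma_\omega(y)\,d\nu\to0\quad\text{as }y\to\infty .$$
So, almost surely, the pair has a centre $x$ with
$$\sum_{l\ne i,j}\ \sum_{y\in B(x,r_0)}\gamma_{\omega_l}(y)<1/4 .$$
The ball $B(x,r_0)$ then lies on one side of each of the other walls, and it meets four large cells. Thus $\{i,j\}$ is strongly shattered by the family of large cells.

It follows that the expected number of large cells is at least $\eta\binom k2$. For large $k$, this contradicts Lemma 5.4. ∎

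## 6 Tracks and splittings

Let $\Omega$ be the system of Proposition 5.1. We shall derive a contradiction from the assumption:

$(\dagger)$ *No amenable subgroup of $G$ has codimension one.*

Call two edges of $\delta h$ adjacent if they lie in a common triangle. The components of the resulting graph are the *tracks* of $h$. Each track is a mod 2 cocycle. Since $X$ is simply connected, it equals $\delta k$ for a unique set $k$ containing its endpoints in $h$. We also refer to $k$ as a track.

If $h$ and $h'$ are nested, then so are their tracks. Indeed, suppose $h\subseteq h'$, and extend $1_h+1_{h'}$ linearly over $X$. The tracks are realised by the components of the disjoint level sets at $3/2$ and $1/2$.

The tracks of the walls $h_\omega$ form a wall system, with counting measure on the fibres over $\Omega$. Essential tracks have positive measure. Otherwise, by Lemma 2.1, the sum of their small sides would be a set of finite mass with coboundary $\delta h_\omega$, and $h_\omega$ would be inessential.

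**Lemma 6.1.** *Almost every essential track is one-ended.*

*Proof.* An essential track $\tau=\delta k$ is infinite, since $G$ is one-ended. By (A3), we need only exclude two ends. In that case write $\tau=\tau^+\sqcup\tau^-$, where the two parts are neighbourhoods of the two ends. Then $\kappa=\delta\tau^+=\delta\tau^-$ is a finite mod 2 cocycle. Its class in $H^2_c(X;\mathbb Z/2)$ depends only on $\tau$. By recurrence, some $g\ne1$ fixes this class.

We show that the class is zero (compare [Fa]). Write $\kappa+g\kappa=\delta b$, with $b$ finite. Then $\sum_{i\in\mathbb Z}g^ib$ is a $\langle g\rangle$-finite cocycle. By $(\dagger)$, it is the coboundary of a $\langle g\rangle$-finite invariant set, which we write as $\sum_{i\in\mathbb Z}g^iF$ with $F$ finite. The cochain $\sum_{i\ge0}g^i(b+\delta F)$ has finite support, and its coboundary is $\kappa$.

Thus there is a finite $b'$ with $\tau^\pm+b'=\delta k^\pm$. Since $G$ is one-ended, other choices of the partition and of $b'$ change $k^\pm$ only by finite sets, up to complementation.

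For some $r$, there are vertices $x\in W(k)$ for which the choices can be made with $\kappa$ and $b'$ inside $B(x,r)$. These vertices accumulate at both ends of $\tau$. Otherwise we could select a finite non-empty subset of $\tau$ equivariantly, contrary to mass transport.

Let $x$ tend to the positive end. The corresponding sets $\delta k^+$ leave every finite set, while staying within distance $r$ of $W(k)$. The expected number of visits to this neighbourhood is finite. So the probability that the walk from $1$ ever crosses $\delta k^+$ tends to zero. Hence only one side of $k^+$ is large. The same holds for $k^-$, and therefore for $k$, a contradiction. ∎

**Lemma 6.2.** *For almost every crossing pair of essential tracks, $\Omega$ is peripheral and the two underlying walls map to the same coset.*

*Proof.* In every other case, the underlying walls are nested or have finite $\Sigma$. If they are nested, then so are the tracks. If $\Sigma$ is finite, then by Lemma 6.1 all but finitely many edges of each track lie on one side of the other. Some corner then has finite coboundary and infinite complement. It is therefore finite, and the tracks do not cross. ∎

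**Theorem 6.3.** *Let $G$ be a torsion-free, one-ended, finitely presented discrete subgroup of $\mathrm{GL}_n(\mathbb C)$ which is not semistable. Then $G$ has no non-trivial normal abelian subgroup, and it has a virtually polycyclic subgroup of codimension one.*

*Proof.* The first assertion was proved in Section 1. For the second, assume $(\dagger)$, and let $\Omega'$ be the system obtained by tidying the essential tracks.

*Step 1: nested tracks.* Suppose that the walls of $\Omega'$ which cross almost no other wall have positive measure, and restrict to these. Almost every pair is then nested. So $d$ is a tree pseudometric, and $G$ acts on the $\mathbb R$-tree which it spans. By Lemma 2.1, $d$ is unbounded, so there is no fixed point.

Given a non-degenerate arc $I$, consider the walls which separate $x$ from $y$ whenever $x,y\in G$ and $I\subseteq[x,y]$. This set has finite measure, at least the length of $I$. By (A1), the stabiliser of $I$ is amenable. Arc stabilisers thus satisfy the ascending chain condition, so the action is stable.

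By [BeF, Theorem 9.5], a finitely presented group with a non-trivial stable action splits over a subgroup which has an abelian quotient with kernel fixing an arc. This contradicts $(\dagger)$.

*Step 2: crossing classes.* So almost every wall of $\Omega'$ crosses a set of walls of positive measure. Consider the measurable subsets of $\Omega'$ which have only a null set of crossings with their complements. They form a purely atomic $\sigma$-algebra. We call its countably many atoms *classes*. By Lemma 6.2, $\Omega$ is peripheral, with a map to $G/P$ say, and each class lies over a single coset.

Let $\mathcal C,\mathcal C'$ be distinct classes. For almost every $k\in\mathcal C$ and $k'\in\mathcal C'$, there are unique sides $k^-$ and $k'^-$ which are disjoint. If $k_1'$ and $k_2'$ cross, they determine the same side $k^-$. So $k^-$ depends only on $k$ and $\mathcal C'$, and similarly for $k'^-$. It follows that each vertex lies outside almost every $k^-$, or outside almost every $k'^-$. (This resembles Behrstock's inequality [Be].)

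For an edge $e$, let $\mathcal C(e)$ be the set of walls of $\mathcal C$ which separate its endpoints. Call a triangle *branched* for $\mathcal C$ if $\mathcal C(e)$ has positive measure for all three of its edges. Of any three vertices, two satisfy the same alternative in the previous paragraph. So a triangle is branched for at most one class. There are therefore only finitely many $G$-orbits of pairs consisting of a class and a triangle branched for it.

*Step 3: moving the walls close to cosets.* Consider the edges $e$ for which $\mathcal C(e)$ has positive measure. Join two of them if they lie in a triangle not branched for $\mathcal C$, and call the components *strands*. The set $\mathcal C(e)$ is constant along a strand. If $A$ is the stabiliser of $\mathcal C$, then the sum of the measures of the $\mathcal C(e)$ over $A$-orbits of edges is finite. So each strand is $A$-finite, and its own stabiliser acts on it with finitely many orbits. That stabiliser preserves $\mathcal C(e)$, so it is amenable by (A1).

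Call a strand *closed* if it meets no branched triangle. A closed strand is a track of the walls in $\mathcal C(e)$. By $(\dagger)$, one of its sides lies within bounded distance of it, so it is inessential. By Step 2, the other strands fall into finitely many orbits. They therefore lie within a uniform distance of the cosets associated with their classes.

Now add the following sets to $h_\omega$, modulo 2:

- the small sides of its inessential tracks;
- the differences between its essential tracks and their tidied versions;
- the small sides of the closed strands of those tidied versions.

By (2) and Lemma 2.1, the total mass added is finite. The resulting walls are still essential and compatible, and we again denote them by $h_\omega$. Their coboundaries are sums of strands which are not closed. So, if $\Omega_P$ denotes the fibre over the coset $P$, there is a bounded neighbourhood $U$ of $P$ with $W_\omega\subseteq U$ for almost all $\omega\in\Omega_P$.

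*Step 4: the contradiction.* The graph on $G\setminus U$ has finitely many $P$-orbits of components. Call a component *deep* if it is not $P$-finite. The vertices outside the deep components form a $P$-finite set. For each component $D$, the set $\delta D$ is finite modulo the stabiliser $P_D$ of $D$ in $P$.

Write $f_x(\omega)=1_{h_\omega}(x)$ for $\omega\in\Omega_P$. As $x$ ranges over a component, this function does not change. We claim that there is a $P$-invariant function $F$ on $\Omega_P$ such that $f_x-F\in L^2$ for all $x$, and $f_x=F$ for all $x$ in deep components.

Suppose $P$ is amenable. Then it has infinite index, so there is a deep component. By $(\dagger)$ there is only one. We take $F=f_x$, with $x$ in that component.

Suppose $P$ is not amenable. Then it fixes a point of $\mathcal E$. By compatibility and Lemma 2.1, each finitely generated non-amenable subgroup of $P$ has a unique invariant function at finite $L^2$ distance from $1_h$. By uniqueness these functions all agree. Let $F$ be their common restriction to $\Omega_P$. If $D$ is deep, then $P_D$ is not amenable, since otherwise neither $D$ nor its complement would be $P_D$-finite, contrary to $(\dagger)$. For $x\in D$, the function $f_x-F$ is a $P_D$-invariant element of $L^2$, so it vanishes by (A1). This proves the claim.

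Extend $F$ to a $G$-invariant function on $\Omega$. Then
$$\|1_h-F\|_2^2=\sum_{x\in P\backslash G}\int_{\Omega_P}(f_x-F)^2\,d\nu<\infty,$$
since only finitely many terms are non-zero. By Lemma 2.1, almost every wall is inessential. This contradiction shows that $(\dagger)$ is false. ∎

## 7 Strongly accessible linear groups

We now drop the standing assumptions on $G$. We use three known results.

*Combination* [MiT]. The fundamental group of a finite graph of finitely presented semistable groups, with finitely generated edge groups, is semistable.

*The algebraic torus theorem* [DuS]. Suppose a finitely generated group has a virtually polycyclic subgroup of codimension one. Then it is virtually polycyclic, or maps onto a Fuchsian group with virtually polycyclic kernel, or splits over a virtually polycyclic subgroup.

*Strong accessibility* [LT]. Suppose a finitely presented group has no slender subgroup mapping onto the infinite dihedral group, and that its ascending chains of slender subgroups stabilise. Then repeatedly passing to the vertex groups of slender JSJ decompositions terminates. By the description of these decompositions [FuP], each terminal group is slender, or maps onto a 2-orbifold group with slender kernel, or does not split over a slender subgroup.

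**Theorem 7.1.** *Every finitely presented discrete subgroup $G$ of $\mathrm{GL}_n(\mathbb C)$ is semistable at infinity, and $H^2(G;\mathbb ZG)$ is free abelian.*

*Proof.* The second assertion follows from the first by [GeM]. Semistability is unchanged on passing to a subgroup of finite index. By [R, Theorem 6.11], we may therefore assume that $G$ is neat, meaning that the eigenvalues of each element generate a torsion-free group. Then $G$ is torsion-free, and each of its subgroups has connected Zariski closure.

We check the hypotheses of strong accessibility. The chain condition was noted in Section 1. Suppose that a slender subgroup $A$ maps onto the infinite dihedral group. Its Zariski closure is connected and solvable, so $A'=[A,A]$ is unipotent. We obtain a surjection $A'\to\mathbb Z$ which is negated by conjugation by some $a\in A$. It extends to a linear functional on the rational Lie algebra spanned by $\log A'$. So $\operatorname{Ad}(a)$ has eigenvalue $-1$. This is a ratio of two eigenvalues of $a$, contrary to neatness.

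Thus $G$ has a finite hierarchy over virtually polycyclic subgroups. The edge groups are finitely presented, and hence so are all the vertex groups. By the combination theorem, it suffices to show that each terminal group $L$ is semistable.

If $L$ has a non-trivial normal abelian subgroup, it is cyclic or one-ended, and so is semistable by Theorem 6.3. This covers every $L$ with a non-trivial virtually polycyclic normal subgroup. If $L$ is trivial, free or a surface group, it is also semistable.

In every remaining case, $L$ does not split over a virtually polycyclic subgroup. It is one-ended by Stallings's theorem [St], and it has no virtually polycyclic subgroup of codimension one by the algebraic torus theorem. By Theorem 6.3, it is semistable. ∎
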